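# A Schwarz lemma for smooth projective families and the hyperbolicity of moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Deng's three hyperbolicity theorems for bases of families of projective manifolds with semi-ample canonical bundle. The proof takes place over a disc and needs neither a compactification nor the theory of degenerating Hodge structures. It also gives more: any complex manifold that effectively parametrizes polarized manifolds with semi-ample canonical bundle is Kobayashi hyperbolic.

## 1. Introduction

A *family* is a proper holomorphic submersion $f:X\to B$ onto a connected complex manifold, together with a relatively ample line bundle $A$ on $X$. Its fibres $X_b$ are assumed connected, of dimension $n\ge1$. We write $K=K_{X/B}$, denote the Kodaira–Spencer map by
$$\mu:T_bB\to H^1(X_b,T_{X_b}),$$
and denote the Kobayashi pseudodistance by $d_B$.

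**Theorem 1.** *Let $X\to B$ be a family and $y\in B$. Suppose that $K_{X_y}$ is semi-ample and that $\mu$ is injective at $y$. Then $d_B(y,z)>0$ for every $z\neq y$.*

The base need not be algebraic, and nothing is assumed about the other fibres. Theorems A, B and C of Deng [De] follow at full strength.

**Corollary 2.** *Let $f:U\to V$ be a smooth projective morphism of quasi-projective manifolds with connected fibres.*

**(A)** *Suppose that $f$, with a polarization, belongs to Viehweg's moduli functor $\mathscr P_h$ of polarized manifolds with semi-ample canonical bundle. If the moduli map $V\to P_h$ is quasi-finite, then $V$ is Brody hyperbolic.*

**(B)** *Suppose that the general fibre has semi-ample canonical bundle and is birational to at most countably many other fibres. Then $V$ is Kobayashi hyperbolic modulo a proper Zariski closed subset.*

**(C)** *If all fibres are minimal of general type and $\mu$ is everywhere injective, then $V$ is Kobayashi hyperbolic.*

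### Previous results

Viehweg and Zuo [VZ] proved (A) for canonically polarized fibres, and Popa, Taji and Wu [PTW] proved it for minimal fibres of general type. Kobayashi hyperbolicity for effectively parametrized canonically polarized families is due to To and Yeung [TY1]. For other proofs and the Calabi–Yau case, see [BPW, Sch, TY2]. Deng [De] proved (A), (B) and (C). Deng, Lu, Sun and Zuo [DLSZ] simplified parts of the construction and strengthened (A) to a big Picard theorem.

All proofs of Corollary 2 known to me are global; see also the survey [Zu]. They compactify the family, apply the Kawamata–Viehweg positivity theorems, and construct a logarithmic Higgs bundle on a birational model of the base. They then use the asymptotics of the Hodge metric to build a negatively curved metric. The argument of [De] also uses weak semistable reduction and, for (C), moduli of stable maps and a refined positivity theorem.

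### What is new

None of those steps occurs here. They are replaced by one statement about a disc and one about a single fibre.

Let $M$ be a projective $n$-fold and $\ell\ge2$. Call $\sigma\in H^0(M,K_M^\ell)$ *transverse* if it is transverse to the zero section, so that its divisor is smooth or empty. It defines a smooth cyclic cover
$$\pi:Z=\{w\in K_M: w^\ell=\sigma\}\longrightarrow M .$$
Regard $w$ as the tautological section of $\pi^*K_M$. If $\alpha$ is a $K_M^{-1}$-valued form on $M$, then
$$j(\alpha)=w\,\pi^*\alpha$$
is an ordinary form on $Z$. Since $\mathcal O_M=\Omega^n_M\otimes K_M^{-1}$ and $T_M=\Omega_M^{n-1}\otimes K_M^{-1}$, we obtain
$$j(1)\in H^{n,0}(Z),\qquad j:H^1(M,T_M)\to H^{n-1,1}(Z).$$
A primitive class $\alpha$ of type $(p,n-p)$ has Hodge norm given by $\|\alpha\|^2=|\int_Z\alpha\wedge\bar\alpha|$.

**Theorem 3 (Schwarz lemma).** *There is a constant $C_n$, depending only on $n$, with the following property. For every family over the unit disc $\mathbb D$, every $\ell\ge 2$ and every transverse $\sigma\in H^0(X_0,K_{X_0}^\ell)$, the class $\mu_0=\mu(\partial_t|_{t=0})$ satisfies*
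$$\|j(\mu_0)\|\le C_n\,\|j(1)\|.$$

**Theorem 4 (infinitesimal Torelli).** *Let $K_M$ be semi-ample, $\sigma$ transverse, and $a\in H^1(M,\Omega_M^1)$ an ample class. If $\nu\in H^1(M,T_M)$ satisfies $\nu\lrcorner a=0$ in $H^2(M,\mathcal O_M)$ and $j(\nu)=0$, then $\nu=0$.*

To prove Theorem 3 we extend $\sigma$ over the disc with a universal bound, and apply a Cauchy-type estimate to the resulting cyclic covers. Choosing a new extension for each disc is what removes the global geometry. Theorem 4 is a diagram chase with the hard Lefschetz theorem.

To my knowledge, Theorem 3 is new, and Theorems 1 and 4 are new in this generality. In particular, Theorem 1 extends (C) to every Kodaira dimension $0,\dots,n$. For semi-ample $K$, generic injectivity of $j\circ\mu$ was proved by a global argument in [De]. Pointwise injectivity is conjectured in [DLSZ, §2.1], where the case of Kodaira dimension one is attributed to X. Lu, Sun and Zuo. Theorem 4 gives it whenever $\mu$ is injective, which is clearly necessary.

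**Borrowed ideas.** The model for Theorem 3 is Royden's theorem that the Teichmüller and Kobayashi metrics agree. Torelli theorems for pluricanonical cyclic covers go back to Kawamata [Ka]. The map $j$ and the iteration of the Higgs field come from Viehweg–Zuo [VZ]. For $K_M$ ample, or nef and big, Theorem 4 follows from the residue sequence and a vanishing theorem [VZ, PTW]. Inequalities like (4) below appear in [TY1, Sch, De]. Lemma 8 is due to Berndtsson and Păun [BP].

## 2. Standard facts

Besides the hard Lefschetz theorem and Grauert's theorems on direct images, we use the following facts. Throughout, $\Delta=\partial^2/\partial t\,\partial\bar t$, and integrals over discs are taken with respect to Lebesgue measure.

**(F1) Deformations.** In a family, $\mu(\xi)\lrcorner c_1(A|_{X_b})=0$ in $H^2(X_b,\mathcal O)$, because $c_1(A)$ stays of type $(1,1)$.

Where $h^1(X_b,T_{X_b})$ is constant, $\mu$ is a map of vector bundles. There, a holomorphic vector field $\xi$ with $\mu(\xi)\equiv0$ lifts to $X$, locally on $B$, by the exact sequence $f_*T_X\to T_B\to R^1f_*T_{X/B}$. The flow of the lift locally trivializes the family along the integral curves of $\xi$.

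**(F2) Hodge theory** ([Gr]; [Vo, Chapters 6 and 10]). Here the fibres may be disconnected. The primitive parts of the spaces $H^{n-k,k}(X_b)$ form holomorphic bundles $E^k$. Their sum $E=\bigoplus_{k=0}^nE^k$ is orthogonal for the smooth Hodge metric. Contraction with $\mu(\xi)$ defines the holomorphic Higgs field $\theta_\xi:E^k\to E^{k+1}$.

Over a domain in $\mathbb C$, put $\theta=\theta_{\partial_t}$. Let $\theta^*$ be its adjoint and $\nabla$ the Chern connection of $E$. Griffiths' curvature formula says that every holomorphic section $e$ of $E$ satisfies
$$\Delta\|e\|^2=\|\nabla_te\|^2+\|\theta^*e\|^2-\|\theta e\|^2. \tag{1}$$

For any Kähler form in the polarizing class, the Hodge norm of a primitive class is the $L^2$ norm of its harmonic representative. It is therefore at most the $L^2$ norm of any Dolbeault representative.

**(F3) Ohsawa–Takegoshi extension** ([OT], in the form of [Si]; see [BP, Theorem A.0]). There is an absolute constant $C_0$ with the following property. Let $X\to\mathbb D$ be the restriction of a family over a larger disc. Let $L$ be a line bundle on $X$ with a possibly singular metric $h$ of semipositive curvature, with $h|_{X_0}\not\equiv\infty$. Then every $u\in H^0(X_0,K\otimes L)$ with $\int_{X_0}|u|_h^2<\infty$ has an extension $\tilde u\in H^0(X,K\otimes L)$ such that
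$$\int_{\mathbb D}\int_{X_t}|\tilde u|_h^2\le C_0\int_{X_0}|u|_h^2 .$$

**(F4) Invariance of plurigenera** [Si]. In a family, $h^0(X_b,K^\ell)$ is constant. Hence every section of $K^\ell$ on a fibre extends over any Stein neighbourhood of the base point. This fact is not needed for Corollary 2; see the final remark.

**(F5) Royden's formula** [Ro]. The pseudodistance $d_B$ is the infimum of the lengths of paths for the infinitesimal metric
$$\kappa_B(\xi)=\inf\{\lambda>0:\ \lambda\gamma'(0)=\xi\text{ for some holomorphic }\gamma:\mathbb D\to B\}.$$

## 3. Proof of the Torelli theorem

The construction of $Z$ and $j$ makes sense with any line bundle $L$ in place of $K_M$. The following description is standard; compare [EV, §3].

**Lemma 5.** *Let $M$ be a projective manifold of pure dimension $n\ge1$ with an ample class $a$. Let $D$ be the divisor of a transverse section of $L^\ell$, where $\ell\ge2$. Then:*

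1. *$j:H^q(M,\Omega_M^p(\log D)\otimes L^{-1})\to H^q(Z,\Omega_Z^p)$ is injective.*
2. *$a\wedge:H^0(M,\Omega^{n-1}_M(\log D)\otimes L^{-1})\to H^1(M,\Omega^n_M(\log D)\otimes L^{-1})$ is bijective.*

*Proof.* The $\ell$-th roots of unity act on $Z$. We claim that $j$ identifies $\Omega^p_M(\log D)\otimes L^{-1}$ with the direct summand of $\pi_*\Omega_Z^p$ consisting of the forms that transform like $w$.

Away from $D$ the cover is étale and this is clear. Near $D$, choose coordinates in which $Z$ is given by $w^\ell=z_1$. The summand is freely generated over $\mathcal O_M$ by the forms $dw\wedge dz_I$ and $w\,dz_J$ with $1\notin I,J$. Since $j(dz_1/z_1)=\ell\,dw$, the claim follows. This proves the first assertion.

The class $\pi^*a$ is ample and invariant. The hard Lefschetz isomorphism $H^0(Z,\Omega^{n-1}_Z)\to H^1(Z,\Omega_Z^n)$ is therefore bijective on each eigenspace. This proves the second assertion. ∎

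*Proof of Theorem 4.* Let $D$ be the divisor of $\sigma$, and put
$$W^p=\Omega_M^p\otimes K_M^{-1},\qquad W^p_{\log}=\Omega^p_M(\log D)\otimes K_M^{-1},\qquad W_D^p=\Omega^p_D\otimes K_M^{-1}|_D .$$
The residue sequences $0\to W^p\to W^p_{\log}\to W_D^{p-1}\to0$ give a diagram with exact rows:
$$
\begin{array}{ccccccc}
H^0(W_{\log}^{n-1})&\xrightarrow{\ r\ }&H^0(W_D^{n-2})&\xrightarrow{\ \delta\ }&H^1(W^{n-1})&\longrightarrow&H^1(W_{\log}^{n-1})\\
\downarrow&&\downarrow&&\downarrow\\
H^1(W_{\log}^{n})&\xrightarrow{\ r\ }&H^1(W_D^{n-1})&\xrightarrow{\ \delta\ }&H^2(W^{n}).
\end{array}
$$
The vertical maps are $a\wedge$, and the squares commute up to sign. The third vertical map is, up to sign, the contraction $H^1(T_M)\to H^2(\mathcal O_M)$ with $a$.

Since $j(\nu)=0$, Lemma 5(1) shows that $\nu$ maps to zero in $H^1(W_{\log}^{n-1})$. So $\nu=\delta\beta$ for some $\beta\in H^0(W_D^{n-2})$. If $n=1$ or $D=\emptyset$, this group is zero and we are done.

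Otherwise, the first vertical map is bijective by Lemma 5(2). The second is injective. Indeed, $K_M|_D$ is semi-ample, so by Bertini's theorem a power of it has a transverse section, with divisor $D'\subset D$. By Lemma 5(2) applied to $D$, the map $a\wedge$ is injective even on the larger space $H^0(D,\Omega_D^{n-2}(\log D')\otimes K_M^{-1}|_D)$.

Now $\delta(a\wedge\beta)=\pm\, a\wedge\nu=0$. Hence $a\wedge\beta=r(a\wedge\eta)$ for some $\eta\in H^0(W^{n-1}_{\log})$. Injectivity of the second vertical map gives $\beta=\pm\, r(\eta)$, and so $\nu=\delta\beta=0$. ∎

## 4. Proof of the Schwarz lemma

### Cyclic covers in a family

Let $X\to B$ be a family and $s\in H^0(X,K^\ell)$, with $\ell\ge 2$. Let $S$ be the set of $b$ for which $s_b=s|_{X_b}$ is not transverse. It is a closed analytic set, being the image under the proper map $f$ of the locus where $s$ and its vertical derivative vanish.

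Let $\pi:\mathbb K\to X$ be the total space of $K$, and let $Z=\{w^\ell=s\}\subset\mathbb K$. Then $Z\to B$ is proper. Over $B\setminus S$ it is smooth and polarized by $\pi^*A$. From now on, $(E,\theta)$ is the Higgs bundle (F2) of this family of covers. The form $e_0=j(1)$ is a holomorphic section of $E^0$, and
$$\|e_0(b)\|^2=\ell\int_{X_b}|s_b|^{2/\ell}. \tag{2}$$

**Lemma 6.**

1. *For $b\notin S$, $\xi\in T_bB$ and $k\ge 0$, we have $\theta_\xi^ke_0=j\big((\mu(\xi)\lrcorner)^k\,1\big)$. In particular, $\theta_\xi e_0=j(\mu(\xi))$.*
2. *If $B$ is a disc and $Q\subset B$ is compact, then each $\|\theta^ke_0\|$ is bounded on $Q\setminus S$.*

*Proof.* For the first assertion we may assume that $B$ is a disc and $\xi=\partial_t$. Cover $X_b$ by charts with coordinates $(t,z)$ and a frame of $K$ in which $s$ equals $1$ or $z_1$. In such a chart the equation of $Z$ does not involve $t$. So the coordinate field $v_i=\partial_t$ of the $i$-th chart lifts to a holomorphic field $\tilde v_i$ on $Z$.

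The cocycles $v_i-v_{i'}$ and $\tilde v_i-\tilde v_{i'}$ represent the Kodaira–Spencer classes $\mu(\xi)$ of $X$ and $\mu_Z(\xi)$ of $Z$, and they are $\pi$-related. Contraction commutes with pull-back for $\pi$-related fields, and it commutes with multiplication by $w$. Therefore
$$\mu_Z(\xi)\lrcorner j(\alpha)=j(\mu(\xi)\lrcorner\alpha)\qquad\text{for all }\alpha\in H^q(X_b,\Omega^p_{X_b}\otimes K^{-1}).$$
Induction on $k$ gives the first assertion.

For the second, choose a smooth $(1,0)$-lift $v$ of $\partial_t$ to all of $X$. The form $\bar\partial v|_{X_t}$ represents $\mu(\partial_t)$. Thus, up to sign, $\theta^ke_0(t)$ is represented by the restriction to $Z_t$ of
$$\phi_k=w\,\pi^*\big((\bar\partial v\,\lrcorner)^k\,1\big).$$
This is a smooth relative $n$-form on all of $\mathbb K\to B$, including the fibres over $S$.

Choose a curvature form $\omega$ of $A$ that is positive on the fibres over $Q$, and a smooth metric on $K$. For small $\varepsilon>0$, the form
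$$\omega'=\pi^*\omega+\varepsilon\, i\partial\bar\partial|w|^2$$
is positive along the fibres of $\mathbb K\to B$ at every point of the compact set $Z|_Q$. Indeed, $i\partial\bar\partial|w|^2$ is a semipositive form that is positive in the $w$-direction, plus $|w|^2$ times a form pulled back from $X$.

By compactness, $|\phi_k|_{\omega'}$ is bounded on $Z|_Q$. Restricting a form to a submanifold does not increase its pointwise norm. For $t\in Q\setminus S$, the form $\omega'|_{Z_t}$ is Kähler and lies in the class $\pi^*c_1(A)$, so the volume of $Z_t$ is independent of $t$. Hence the $L^2$ norms of the forms $\phi_k|_{Z_t}$ are bounded. By (F2), so are the Hodge norms. ∎

### A Cauchy estimate

**Lemma 7.** *Suppose that $B$ is a disc containing $\overline{\mathbb D}$ and that $0\notin S$. Then*
$$\|\theta e_0(0)\|^2\le C\int_{\mathbb D}\|e_0\|^2,$$
*where $C$ depends only on $n$.*

*Proof.* Put $e_k=\theta^ke_0$ and $N_k=\|e_k\|^2$, so that $N_{n+1}=0$. The set $S$ is discrete, and the $N_k$ are bounded near it by Lemma 6. With $\rho=1-|t|^2$, define the finite numbers
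$$I_k=\int_{\mathbb D}\rho^{2k}N_k .$$

*Step 1: $I_k\le C I_0$ for all $k$.* Let $1\le k\le n$. Off $S$, formula (1) gives
$$\|\theta^*e_k\|^2\le\Delta N_k+N_{k+1}. \tag{3}$$
Since $N_k=\langle e_k,\theta e_{k-1}\rangle=\langle\theta^*e_k,e_{k-1}\rangle$, we also have
$$N_k\le N_{k-1}^{1/2}\,\|\theta^*e_k\|. \tag{4}$$

By (3), for a large constant $c$ the bounded function $N_k+c|t|^2$ is subharmonic off $S$ in a neighbourhood of $\overline{\mathbb D}$. It therefore extends subharmonically across $S$. So the distribution $\Delta N_k$ is a measure whose mass on $S$ is nonnegative.

Test this measure against $\rho^{2k+2}$, which is of class $C^2$ when extended by zero. Since $\Delta\rho^m\le m^2\rho^{m-2}$, we get
$$\int_{\mathbb D\setminus S}\rho^{2k+2}\Delta N_k\le\int_{\mathbb D}N_k\,\Delta\rho^{2k+2}\le(2k+2)^2I_k .$$
By (4), the Cauchy–Schwarz inequality and (3),
$$I_k^2\le I_{k-1}\int_{\mathbb D\setminus S}\rho^{2k+2}\|\theta^*e_k\|^2\le I_{k-1}\big((2k+2)^2I_k+I_{k+1}\big).$$
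Starting from $I_{n+1}=0$, descending induction gives $I_k\le c_kI_{k-1}$, where $c_{n+1}=0$ and $c_k=(2k+2)^2+c_{k+1}$. This proves Step 1.

*Step 2: the mean value inequality.* Let $e=e_0+\dots+e_n$. The summands are orthogonal and $\theta e=e-e_0$, so $\|\theta e\|\le\|e\|$. Put $u=\exp(|t|^2)\,\|e\|^2$. Off $S$, formula (1) gives
$$\Delta u=\exp(|t|^2)\Big(\|\nabla_te+\bar te\|^2+\|\theta^*e\|^2+\|e\|^2-\|\theta e\|^2\Big)\ge0 .$$
Being bounded, $u$ extends subharmonically to $\mathbb D$. Since $\rho\ge3/4$ for $|t|\le1/2$,
$$N_1(0)\le u(0)\le\frac4\pi\int_{|t|<1/2}u\le C'\sum_{k=0}^nI_k,$$
with $C'$ depending only on $n$. Step 1 completes the proof. ∎

### Extension with a universal bound

The next lemma is a special case of [BP, Theorem 0.1]. We include its short proof.

**Lemma 8.** *Consider a family over a disc containing $\overline{\mathbb D}$, and let $0\ne\sigma\in H^0(X_0,K^\ell)$. Then $\sigma$ has an extension $s$ over $\mathbb D$ with*
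$$J(s):=\int_{\mathbb D}\int_{X_t}|s_t|^{2/\ell}\le2C_0\int_{X_0}|\sigma|^{2/\ell}.$$

*Proof.* Put $m=C_0\int_{X_0}|\sigma|^{2/\ell}$. By (F4), applied over the larger disc, there is an extension $s$ with $J(s)<\infty$.

Apply (F3) to $L=K^{\ell-1}$ with the semipositive singular metric $|s|^{-2(\ell-1)/\ell}$. We obtain an extension $s'$ of $\sigma$ with
$$\int_{\mathbb D}\int_{X_t}|s'|^2\,|s|^{-2(\ell-1)/\ell}\le m .$$
Hölder's inequality gives $J(s')/m\le(J(s)/m)^{1-1/\ell}$. After finitely many repetitions we reach an extension with $J\le2m$. ∎

*Proof of Theorem 3.* Apply Lemma 8 in the coordinate $2t$. This gives an extension $s$ of $\sigma$ over $\{|t|<1/2\}$. By (2), its section $e_0$ satisfies
$$\int_{|t|<1/2}\|e_0\|^2\le \tfrac12C_0\,\|e_0(0)\|^2 .$$
We have $0\notin S$ because $\sigma$ is transverse. Lemma 7, applied in the coordinate $4t$, now gives $\|\theta e_0(0)\|\le C_n\|e_0(0)\|$. By Lemma 6(1), $\theta e_0(0)=j(\mu_0)$, while $e_0(0)=j(1)$. ∎

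## 5. Hyperbolicity

*Proof of Theorem 1.* By Bertini's theorem, $K_{X_y}^\ell$ has a transverse section for some $\ell\ge2$. By (F4), it extends to a section $s$ over a neighbourhood $B'$ of $y$. Shrink $B'$ so that every $s_b$ is transverse. By Lemma 6(1),
$$F(\xi)^2=\frac{\|j(\mu(\xi))\|^2}{\|j(1)\|^2}=\frac{\|\theta_\xi e_0\|^2}{\|e_0\|^2}$$
is a smooth semipositive Hermitian form on $T_{B'}$. It is positive definite at $y$, by (F1), Theorem 4 and the injectivity of $\mu$. Shrink $B'$ so that it is positive definite everywhere.

Let $\gamma:\mathbb D\to B$ be any holomorphic map with $\gamma(0)\in B'$. Apply Theorem 3 to the pulled-back family, with $\sigma=s_{\gamma(0)}$. This gives $F(\gamma'(0))\le C_n$. Hence
$$\kappa_B\ge F/C_n\quad\text{on }T_{B'}.$$

Given $z\neq y$, choose a closed coordinate ball in $B'$, centred at $y$, that does not contain $z$. Every path from $y$ to $z$ must reach the boundary of this ball. Its $\kappa_B$-length is therefore bounded below by a positive constant. By (F5), $d_B(y,z)>0$. ∎

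*Proof of Corollary 2.* We may assume that $V$ is connected and that the fibres have positive dimension, since otherwise each hypothesis forces $V$ to be a point.

**(C)** By the base point free theorem, a nef and big canonical bundle is semi-ample. So Theorem 1 applies at every point of $V$.

**(B)** Choose a fibre on which some $K^\ell$ is globally generated. By (F4), the map $f^*f_*K^\ell\to K^\ell$ is surjective along this fibre. As $f$ is proper, it is surjective over a nonempty Zariski open set $V_0\subset V$. Shrink $V_0$ so that $h^1(U_y,T_{U_y})$ and the rank of $\mu$ are constant on it.

If $\mu$ had a kernel on $V_0$, then by (F1) every point of $V_0$ would lie on a disc of mutually isomorphic fibres. This contradicts the hypothesis. So Theorem 1 applies at every point of $V_0$. Thus $d_V(p,q)>0$ for all distinct $p,q$ that do not both lie in $V\setminus V_0$.

**(A)** Let $\gamma:\mathbb C\to V$ be holomorphic, and pull the family back to $\mathbb C$. Fix $t_0$, let $\mu_{t_0}$ be the Kodaira–Spencer class of $\partial_t$ there, and choose a transverse pluricanonical section on that fibre. Theorem 3, applied to the discs $t\mapsto t_0+Rt$, gives
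$$R\,\|j(\mu_{t_0})\|\le C_n\|j(1)\|\qquad\text{for all }R>0 .$$
So $j(\mu_{t_0})=0$, and $\mu_{t_0}=0$ by (F1) and Theorem 4.

This holds for every $t_0$. By (F1), the pulled-back family is trivial over some small disc. In such a trivialization the integral Chern class of the polarization is constant. The points of $P_h$ are polarized manifolds up to isomorphism and numerical equivalence of the polarization [Vi, §7.6]. Hence $\gamma$ maps this disc into one fibre of $V\to P_h$. That fibre is finite, so $\gamma$ is constant. ∎

**Remark.** Corollary 2 does not require Siu's theorem (F4). We used only that $h^0(X_b,K^\ell)$ is constant near the point under consideration. Sections on the nearby fibres then extend locally by Grauert's theorem, and over discs by Cartan's Theorem B.

In (C), this constancy follows from Kawamata–Viehweg vanishing. In (B), choose the initial fibre very general, and shrink $V_0$ so that $h^0(K^\ell)$ is constant on it. In (A), it suffices to treat the points $t_0$ outside the countable set where some plurigenus jumps.
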